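\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

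\title[Density of rational equivalence classes]{Density of rational equivalence classes of points on holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set of points that are rationally equivalent to a given point of a projective holomorphic symplectic variety of $K3^{[n]}$-type. For every $n$ and every polarization type, we show that this set is Zariski dense when the variety and the point are very general, and dense in the Euclidean topology when they are generic in the sense of Baire. This extends a theorem of Maclean on $K3$ surfaces. As an application, a very general polarized variety of $K3^{[n]}$-type has infinitely many generically finite symplectic self-correspondences.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a projective $K3$ surface. By Mumford's theorem \cite{Mum}, a very general point of $S$ is rationally equivalent to at most countably many others. Maclean \cite{Mac} proved that, for a generic surface and a generic point, this countable set is dense in the Euclidean topology. The reason is that $S$ is covered by curves of genus one, and that two points of such a curve which differ by torsion are rationally equivalent in $S$.

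Our purpose is to prove the same statement in higher dimension, where no such covering families are known in general.

By a \emph{holomorphic symplectic} manifold we mean a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form $\sigma$. We write $q$ for its Beauville--Bogomolov form. Deformations of the Hilbert scheme of $n$ points on a $K3$ surface are said to be of \emph{$K3^{[n]}$-type}. A polarized family $\cX\to B$ over a smooth connected quasi-projective base is \emph{locally complete} if it is a universal deformation of each of its polarized fibres.

\begin{definition}
The \emph{orbit} $O_x$ of a point $x$ of a smooth projective variety $X$ is the set of points $x'$ such that $[x']=[x]$ in $CH_0(X)$.
\end{definition}

\begin{thm}\label{thm:main}
Let $n\geq 2$, and let $\cX\to B$ be a locally complete family of polarized holomorphic symplectic varieties of $K3^{[n]}$-type. For $x\in\cX_b$, let $O_x$ be its orbit in $\cX_b$.
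\begin{enumerate}
\item For $x$ in a dense $G_\delta$ subset of $\cX$, the orbit $O_x$ is dense in $\cX_b$ for the Euclidean topology.
\item For $x$ outside a countable union of proper algebraic subvarieties of $\cX$, the orbit $O_x$ is Zariski dense in $\cX_b$.
\end{enumerate}
\end{thm}

\begin{rmk}
There is no condition on the dimension, or on the degree and divisibility of the polarization. The genericity assumptions are of the same kind as in \cite{Mac}, and we do not know how to remove them.
\end{rmk}

\begin{cor}\label{cor:corr}
Let $X$ be a very general polarized variety of $K3^{[n]}$-type. Consider the subvarieties $\Sigma\subset X\times X$ that are generically finite and dominant over both factors and consist of pairs of rationally equivalent points. Their union is Zariski dense, and $pr_1^*\sigma=pr_2^*\sigma$ on each of them.
\end{cor}

Let us compare this with earlier work. Maclean's theorem can be carried over to Hilbert schemes, and then to moduli spaces of sheaves on $K3$ surfaces by \cite{OG,Voi15,MZ}. These only fill countably many divisors of $B$. The subvarieties of Corollary \ref{cor:corr} are $K$-isocorrespondences in the sense of Voisin \cite{Voi04}. She constructed such correspondences on varieties covered by abelian varieties, on anticanonical divisors of rationally connected varieties, and on varieties of linear subspaces such as the variety of lines of a cubic fourfold. For an arbitrary polarization, the known rational equivalences between points come from uniruled divisors \cite{CMP,MP}, and more generally from the positive-dimensional orbits studied in \cite{Voi16}. These miss the very general point. As far as we know, it was open in general whether the orbit of a very general point contains a second point.

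The proof uses rational curves that lie on a larger holomorphic symplectic variety. We specialize to $S^{[n]}$ and send a subscheme $Z$ to $Z+Z'\in S^{[N]}$, where $Z'$ moves in a linear series on a curve. (The resulting coisotropic subvarieties are of the kind studied in \cite{KLM}.) There are then three steps.
\begin{enumerate}
\item[(a)] This construction follows all polarized deformations of $S^{[n]}$, and rational equivalences descend along it (Section \ref{s:complexes}). We use Addington's functor \cite{Add}, in the spirit of Markman and Mehrotra \cite{MM}, and Markman's formula for the diagonal \cite{Mar02}, as Marian and Zhao do in \cite{MZ}.
\item[(b)] Suitable trees of rational curves deform along their Hodge locus (Section \ref{s:curves}). This rests on the dimension count of Ran \cite{Ran}, Amerik--Verbitsky \cite{AV15} and Charles--Mongardi--Pacienza \cite{CMP}. The same count, applied to complexes, is what makes (a) work.
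\item[(c)] Some deformations of $S^{[N]}$ contain enough such trees (Section \ref{s:fibrations}). We produce curves by iterating parabolic automorphisms \cite{AV23,AC}, and we correct their classes by attaching chains of components of singular fibres. The last device is a variant of the rigidifiers of Li and Liedtke \cite{LL} and of the regenerations of \cite{CGL,MP}.
\end{enumerate}
The theorem is proved in Section \ref{s:proof}. All varieties are complex, and ``almost all'' refers to Lebesgue measure.

\section{Hilbert schemes and an incidence variety}\label{s:hilb}

\subsection{Special points of the base}
Put $m=2n-2$. We have $H^2(S^{[n]},\Z)=H^2(S,\Z)\oplus\Z\delta$, where $2\delta$ is the exceptional divisor and $q(\delta)=-m$. We identify curve classes with rational divisor classes by means of $q$. The exceptional curves have class $r=\delta/m$.

\begin{prop}\label{prop:ample}
Fix a connected component of the moduli space of polarized varieties of $K3^{[n]}$-type. There are an integer $\Delta>0$ and infinitely many integers $\mu>0$ with the following property. If $(S,H)$ is a general primitively polarized $K3$ surface with $mH^2=\mu^2+\Delta$, then $h=mH-\mu\delta$ is ample on $S^{[n]}$, and the primitive class on its ray defines a point of the given component.
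\end{prop}

\begin{proof}
By \cite[Corollary 2.8 and Remark 2.9]{CMP}, the primitive curve class dual to the polarization can be deformed to a class $H-\mu r$ on some $S^{[n]}$, and $\mu$ may be chosen freely in its residue class modulo $m$. The integer $\Delta=m\,q(H-\mu r)$ does not depend on this choice.

It is enough to prove that $h$ is ample when $\NS(S)=\Z H$ and $\mu\geq m(n+3)/2$. We have $q(h)>0$ and $h\cdot r>0$. By \cite[Theorem 12.2]{BM}, any other extremal ray of negative square of the Mori cone is spanned by an integral class $R=cH-zr$ with $c>0$ and $q(R)\geq-(n+3)/2$. Suppose that $h\cdot R=mcH^2-\mu z\leq0$. Then $z>c\mu$, so that
$$m\,q(R)=mc^2H^2-z^2\leq -z(z-c\mu)\leq -z<-\mu,$$
a contradiction.
\end{proof}

For such a $\mu$, we write
$$H^2=2g-2,\qquad d=g-1+\mu,\qquad N=n+d,$$
and we take $\mu$ so large that $g\geq n$. Let $X=S^{[n]}$ and $M_0=S^{[N]}$. We regard them as the moduli spaces of the sheaves $I_Z$ and $I_\xi(H)$, whose Mukai vectors are
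$$v=(1,0,1-n)\quad\text{and}\quad u=v+w,\qquad\text{where } w=(0,H,-\mu).$$
Thus $H^2(X,\Z)=v^\perp$ and $H^2(M_0,\Z)=u^\perp$. Both lattices contain $\Pi=\langle v,w\rangle^\perp$. In the first one $\Pi=h^\perp$. In the second one $\Pi=\eta^\perp$, where $\eta$ is a primitive combination of $H$ and of half the exceptional divisor. Since $\langle v,w\rangle$ is positive definite, we can take $\eta$ in the positive cone.

By \cite{BHT}, there is an integer $\nu$ such that the K\"ahler cone of any manifold of $K3^{[N]}$-type is cut out in the positive cone by integral $(1,1)$-classes of square between $-\nu$ and $-1$. Fix a prime
$$\ell\equiv-1\pmod{8\,\nu!\,(2N-2)\,q(\eta)}.$$
By quadratic reciprocity,
\begin{equation}\label{eq:residue}
-j\,q(\eta)\ \text{ is not a square modulo $\ell$ for } 1\leq j\leq\nu.
\end{equation}

\begin{definition}
A point of $B$ is \emph{special} if its fibre is a pair $(S^{[n]},h)$ as above, where $S$ is very general among the $K3$ surfaces with $\NS(S)=\Z H\oplus\Z f$, $f^2=0$, and $H\cdot f$ equal to a given multiple of $\ell$ larger than $H^2+2$.
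\end{definition}

Such a surface has no $(-2)$-class. The system $|f|$ is a genus one fibration with $24$ nodal fibres and monodromy group $SL_2(\Z)$.

\begin{lem}\label{lem:dense}
Special points are dense in $B$ for the Euclidean topology.
\end{lem}

\begin{proof}
By \cite{CU}, the union of infinitely many distinct Noether--Lefschetz divisors is dense in each of the moduli spaces under consideration. We apply this to the divisors obtained by varying $\mu$, and then, in each moduli space of pairs $(S,H)$, to those obtained by varying $H\cdot f$.
\end{proof}

Until the end of Section \ref{s:fibrations} we fix a special point $0\in B$.

\subsection{The incidence variety}
Let $Y_0$ be the moduli space of line bundles $F$ with $\chi(F)=-\mu$ on smooth curves of $|H|$. These sheaves have Mukai vector $w$, and $\dim Y_0=2g$. Let $T_0\subset M_0\times Y_0$ be the scheme of pairs $(G,F)$ with $\Hom(G,F)\neq0$.

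Take $Z\in X$, $C\in|H|$ and $Z'\in\Sym^dC$, all general. They define a point of $T_0$ through the sequence
\begin{equation}\label{eq:ses}
0\to I_Z\to G=I_{Z+Z'}(H)\xrightarrow{\ \varphi\ } F=K_C(-Z')\to0.
\end{equation}
Here $\Hom(G,F)=\C\varphi$ and $\Ext^2(G,F)=0$, so $\dim\Ext^1(G,F)=1+\langle u,w\rangle=g+d$.

\begin{lem}\label{lem:petri}
The map $\Ext^1(G,G)\to\Ext^1(G,F)$ induced by $\varphi$ is surjective. Near $(G,F)$, the scheme $T_0$ is smooth over $Y_0$ and coincides with the variety of triples $(Z,C,Z')$.
\end{lem}

\begin{proof}
The Serre dual map is $\Ext^1(F,G)\to\Ext^1(G,G)$. Its kernel is the cokernel of $\Hom(G,G)\to\Hom(I_Z,G)=H^0(I_{Z'}(H))$. As $d\geq g$, the only curve of $|H|$ through $Z'$ is $C$, and this cokernel vanishes. Hence $T_0$ is smooth over $Y_0$, and its dimension is $2N+2g-(g+d)=2n+g+d$. This is also the dimension of the variety of triples.
\end{proof}

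Let $p:T_0\to X$ and $\iota:T_0\to M_0$ be the maps given locally by $Z$ and $G$. The fibre product $W_0=T_0\times_{Y_0}T_0$ has dimension $2n+2N$. It carries maps $p,\iota$ from the first factor and $p',\iota'$ from the second. We say that a pair of Lagrangian subspaces $L\subset T_{\iota(\omega)}M_0$ and $L'\subset T_{\iota'(\omega)}M_0$ is \emph{transverse} at $\omega\in W_0$ if
\begin{equation}\label{eq:transverse}
(dp,d\iota,d\iota'):T_\omega W_0\longrightarrow TX\oplus TM_0/L\oplus TM_0/L'
\end{equation}
is an isomorphism.

\begin{lem}\label{lem:transverse}
There is a transverse pair at the point given by two general triples $(Z,C,Z')$ and $(Z_1,C,Z')$.
\end{lem}

\begin{proof}
The map $\iota$ is an immersion of $T_0$, of codimension $d-g$. The fibres of $T_0\to X\times Y_0$ are the linear systems $|Z'|\cong\PP^{d-g}$, and $\iota^*\sigma$ is the pull-back of a sum of $2$-forms on $X$ and $Y_0$. So the tangent space of $T_0$ is coisotropic, and its reduction is the orthogonal sum $T_ZX\oplus T_FY_0$. Every Lagrangian subspace of the reduction is the isomorphic image of $L\cap TT_0$ for some Lagrangian $L$.

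As $g\geq n$, there is a symplectic splitting $T_FY_0=V\oplus V'$ with $\dim V=2n$. Take complementary Lagrangians $L_1,L_2\subset V'$. Let $L$ induce the sum of $L_1$ and the graph of an anti-symplectic isomorphism $T_ZX\to V$. Define $L'$ in the same way from $L_2$ and $T_{Z_1}X$. A vector in the kernel of \eqref{eq:transverse} has its $Y_0$-component in $L_1\cap(V\oplus L_2)=0$, and is therefore zero.
\end{proof}

\section{Deforming the incidence variety}\label{s:complexes}

The surface $S$ does not follow a general deformation of $(X,h)$. We therefore replace the sheaves of \eqref{eq:ses} by twisted complexes on $X$.

\subsection{Twisted complexes}
Let $\mathfrak X\to X$ be the gerbe of $\kappa$-th roots of $\cO(H)$ and $\cO(\delta)$, where $\kappa=m\mu(m+\mu)$. Its band is finite, so it extends to every infinitesimal deformation of $X$, and to $\cX$ over an \'etale neighbourhood of $0$. We denote these extensions by the same letter. With $\mathcal I$ the universal ideal sheaf on $S\times X$, set
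$$\Psi E=Rpr_{X*}R\mathcal Hom(\mathcal I,pr_S^*E)\otimes\cO(-\delta/m),\qquad E\in D^b(S).$$
Up to duals, shift and twist, this is the Fourier--Mukai functor with kernel $\mathcal I$. Addington \cite{Add} proved that the composition of the latter with its right adjoint is $\bigoplus_{j=0}^{n-1}[-2j]$. It follows that
\begin{equation}\label{eq:addington}
\Ext^i(\Psi E,\Psi E')\cong\bigoplus_{j=0}^{n-1}\Ext^{i-2j}(E,E').
\end{equation}
In particular, on sheaves, $\Psi$ is an isomorphism on $\Ext^i$ for $i\leq1$. The complexes $\Psi F$ and $\Psi G$ have ranks $-\mu$ and $-m-\mu$, and both have first Chern class $-h/m$.

After a twist by a rational multiple of $\delta$, the Mukai vector of $\mathcal I$ takes the form $v+a_1+a_2+\cdots$, with $a_i\in H^*(S)\otimes H^{2i}(X)$ and $\langle a_1,v\rangle=0$. This is the twist used to define $\Psi$. Up to sign, $\ch_i(\Psi E)=\langle a_i,v(E)\rangle$, and $a_1$ is the identification of $v^\perp$ with $H^2(X)$. Markman \cite{Mar08} showed that a finite index subgroup of $O(v^\perp)$ acts on the ring $H^*(X,\Q)$, extending its action on $H^2$, in such a way that the $a_i$ are invariant.

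\begin{prop}\label{prop:unobstructed}
Let $E$ be a simple sheaf on $S$ with Mukai vector $u$ or $w$. The deformations of $\Psi E$ are unobstructed over $\Def(X,h)$.
\end{prop}

\begin{proof}
Twisting $\Psi E$ by a line bundle on $\mathfrak X$ with class in $\Q h$, we get a complex $K$ with trivial determinant. This line bundle extends over $\Def(X,h)$, because a power of it does. So we may work with $K$.

We deform $K$ over the whole formal space $\Def(X)$, which has dimension $21$. By \eqref{eq:addington}, $\Ext^2(K,K)$ has dimension $2$. The trace of an obstruction is the obstruction to deforming the determinant (see \cite{HT}), and $K$ has nonzero rank. So the obstructions lie in a space of dimension $1$. With $e=\dim\Ext^1(K,K)$, the hull of the pair $(X,K)$ is thus defined by one equation in $\Def(X)\times\widehat{\mathbb A}^e$. We will show that it is contained in the smooth hypersurface $\Def(X,h)\times\widehat{\mathbb A}^e$. It is then equal to it.

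Let $q^\vee\in H^4(X,\Q)$ be the dual of $q$, and consider the form
$$Q(a,b)=\int_X\ch_2(K)\,a\,b\,(q^\vee)^{n-2}$$
on $H^2(X)$. The class $\ch_2(K)$ is the sum of $\pm\langle a_2,v(E)\rangle$ and a nonzero multiple of $h^2$. The standard representation of $SO(23)$ has no invariant trilinear form, so by Markman's result the first term contributes a multiple of $q$. By Fujiki's relation we get
$$Q(a,b)=c\,q(a,b)+c'\,q(h,a)\,q(h,b),\qquad c'\neq0.$$

Suppose that $(X,K)$ deforms over an Artin ring $A$. Then $K^{\otimes\kappa}$ descends to a perfect complex on $X_A$, so the horizontal extension of $\ch_2(K)$ lies in $F^2H^4_{dR}(X_A/A)$. Let $\sigma_A$ generate $F^2H^2_{dR}$, and let $b\in F^1H^2_{dR}$ lift $h$. We have $Q(\sigma_A,b)=0$, since the integrand lies in $F^{2n+1}$, and $q(\sigma_A,b)=0$. As $q(h,b)$ is a unit, $q(h,\sigma_A)=0$. This is the equation of $\Def(X,h)$.
\end{proof}

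Simple twisted complexes without negative self-extensions on the fibres of $\cX$ are parametrized by an algebraic space $\mathrm{Spl}$. (Apply \cite{Lie} to a Severi--Brauer scheme over $\cX$.) By \eqref{eq:addington}, $\Psi$ embeds $M_0$ and $Y_0$ as open subspaces of its fibre over $0$. By Proposition \ref{prop:unobstructed}, $\mathrm{Spl}$ is smooth over $B$ along them.

From now on we replace $B$ by a small ball around $0$. Since $M_0$ is compact, we can glue finitely many analytic charts of $\mathrm{Spl}$ into a smooth proper family $\cM\to B$ with central fibre $M_0$ and an \'etale map $\cM\to\mathrm{Spl}$. The fibres $\cM_b$ are of $K3^{[N]}$-type. Similarly, let $\cY\to B$ be a chart around the point $F$ of \eqref{eq:ses}. Points of $\cM_b$ and $\cY_b$ are complexes on $\mathfrak X_b$.

\begin{lem}\label{lem:periods}
The family $\cM$ identifies $B$ with $\Def(M_0,\eta)$.
\end{lem}

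\begin{proof}
The local universal complexes glue to a twisted complex on $\mathfrak X\times_B\cM$. Its class $\ch_2-c_1^2/(2\operatorname{rk})$ is insensitive to twists, and gives a flat family of Hodge classes. Over $0$, its component in $H^2(X)\otimes H^2(M_0)$ is $\pm\mathrm{id}_\Pi$ plus a multiple of $h\otimes\eta$. This follows from the description of $a_1$ and its analogue for $M_0$. So this morphism of Hodge structures identifies the period of $\cX_b$, which is a line in $\Pi\otimes\C$, with the period of $\cM_b$. We conclude by the local Torelli theorem.
\end{proof}

\subsection{Descending rational equivalences}

\begin{prop}\label{prop:descent}
Near the point given by \eqref{eq:ses}, $T_0$ extends to a submanifold $\cT\subset\cM\times_B\cY$, smooth over $\cY$, and $p$ extends to a holomorphic map $p:\cT\to\cX$ over $B$. For $(\mathcal G,\mathcal F)\in\cT_b$ we have
\begin{equation}\label{eq:point}
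[p(\mathcal G,\mathcal F)]=c_{2n}([\mathcal F]-[\mathcal G])\quad\text{in }CH_0(\cX_b)_\Q.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:addington}, a local minimal model of $R\Hom(\mathcal G,\mathcal F)$ on $\cM\times_B\cY$ begins with a map $\cO\to\cO^{g+d}$. Let $\cT$ be its zero locus. It is smooth over $\cY$ by Lemma \ref{lem:petri}. Over $\cT$ the morphism $\Psi\varphi$ extends, and gives a triangle $\mathcal K\to\mathcal G\to\mathcal F$ in which $\mathcal K$ is a deformation of $\Psi I_Z$.

The derived fibre of $\Psi I_Z$ at $Z_1\in X$ is $\Ext^*(I_{Z_1},I_Z)$. Hence $\Psi I_Z[1]$ is a vector bundle of rank $2n-2$ away from $Z$. Near $Z$ it has a minimal model
$$\cO\xrightarrow{\ \alpha\ }\cO^{2n}\xrightarrow{\ \alpha'\ }\cO.$$
The derivatives of $\alpha$ and $\alpha'$ at $Z$ are the Kodaira--Spencer isomorphism and its Serre dual. For nearby $t\in\cT_b$, each of the deformed maps $\alpha_t,\alpha'_t$ therefore has a single simple zero. Let $p(t)$ be the zero of $\alpha_t$. The components of $\alpha_t$ form a regular sequence and $\alpha'_t\alpha_t=0$, so $\alpha'_t$ also vanishes at $p(t)$.

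Consequently $\mathcal K_t[1]$ is a vector bundle of rank $2n-2$ away from $p(t)$. Its class $c_{2n-1}$ vanishes, and $c_{2n}$ is a multiple of $[p(t)]$. In particular $c_{2n}$ is unchanged by twisting with a line bundle. Its degree is locally constant, and equals $1$ at the initial point by Markman's formula for the diagonal \cite[Theorem 1]{Mar02}.
\end{proof}

Apply this at the two triples of Lemma \ref{lem:transverse}, and let $\cW$ be the fibre product over $\cY$ of the two germs. It is smooth over $B$, extends $W_0$, and carries maps $p,p':\cW\to\cX$ and $\iota,\iota':\cW\to\cM$.

\begin{cor}\label{cor:descent}
Let $\omega\in\cW_b$. If $\iota(\omega)$ and $\iota'(\omega)$ are joined by a chain of rational curves in $\cM_b$, then $p(\omega)$ and $p'(\omega)$ are rationally equivalent in $\cX_b$.
\end{cor}

\begin{proof}
A map $\PP^1\to\cM_b$ gives local families of complexes. They glue on $\mathfrak X_b\times\PP^1$, since negative extensions and $H^2(\PP^1,\cO^*)$ vanish. The result has an algebraic $K$-theory class by GAGA. So $\iota(\omega)$ and $\iota'(\omega)$ have the same Chern classes in $CH^*(\cX_b)_\Q$. The complex $\mathcal F$ is common to both factors, and \eqref{eq:point} gives the equality in $CH_0(\cX_b)_\Q$. By Roitman's theorem, $CH_0(\cX_b)$ has no torsion.
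\end{proof}

\section{Trees of rational curves}\label{s:curves}

Let $M$ be a manifold of $K3^{[N]}$-type. We use the following count, for which see \cite{Ran} and the proof of \cite[Proposition 3.1]{CMP}. By Riemann--Roch, every component of the space of deformations of a nonconstant genus zero stable map over $\Def(M)$ has dimension at least $21+2N-3$. This space lies over the Hodge locus of the class of the map, which is a smooth hypersurface.

We call an immersion $\PP^1\to M$ a \emph{standard curve} if its normal bundle is $\cO(-2)\oplus\cO^{2N-2}$. By the count above, its deformations are smooth of relative dimension $2N-2$ over the Hodge locus. In $M$ they sweep out an immersed hypersurface, whose tangent space at each point is the $\sigma$-orthogonal of the tangent line to the curve.

\begin{definition}
A \emph{symplectic tree} is a genus zero stable map whose components are standard curves, and such that at each node the tangent lines of the two branches are not $\sigma$-orthogonal.
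\end{definition}

\begin{prop}\label{prop:tree}
Consider a symplectic tree with two marked points on a component $R$, and let $\cZ$ be the germ of its deformations over $\Def(M)$. Then $\cZ$ lies over the Hodge locus of the class of the tree, and all its components have dimension at least $20+2N$. Its fibre over $M$ is identified, as a set, with the $2N$-dimensional germ of deformations of the pointed curve $R$.
\end{prop}

\begin{proof}
Only the last assertion needs proof. We first show that no node can be smoothed in $M$. Near a node, a family of deformations is the restriction to $\{z_1z_2=s\}$ of a family of holomorphic maps $\Phi(z_1,z_2)$ from a bidisc to a ball of $M$. On this ball write $\sigma=d\lambda$, and put $\Phi^*\lambda=\lambda_1dz_1+\lambda_2dz_2$. Expanding in power series, we find
$$\oint_{|z_1|=\epsilon,\ z_2=s/z_1}\Phi^*\lambda
=2\pi i\,s\Big(\frac{\partial\lambda_1}{\partial z_2}(0)-\frac{\partial\lambda_2}{\partial z_1}(0)+O(s)\Big).$$
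The factor in parentheses is a unit, by the condition at the node.

The circle of integration cuts the curve in two. Capping one half with a disc inside the ball gives a $2$-cycle homologous to a union of components of the tree, so its $\sigma$-period is zero. As $\sigma$ vanishes on holomorphic curves, Stokes' formula identifies this period with the integral above, up to sign. Hence $s=0$.

Each component is transversal to the hypersurfaces swept out by its neighbours. So a deformation of $R$ determines uniquely a deformation of the adjacent components, and by induction of the whole tree.
\end{proof}

\section{Fibres of $\cM$ with many Lagrangian fibrations}\label{s:fibrations}

\subsection{Choice of the fibre}
The system $|f|$ induces a Lagrangian fibration $M_0\to\Sym^N\PP^1=\PP^N$. By \cite{Mat}, it deforms to a fibration $\pi:\cM_b\to\PP^N$ along the hypersurface $B_f\subset B$ where $f$ stays algebraic. As in \cite{AV17}, we obtain automorphisms by removing all walls.

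\begin{lem}\label{lem:lattice}
There are points $b\in B_f$ arbitrarily close to $0$ such that $\NS(\cM_b)$ has rank $3$ and the ample cone of $\cM_b$ is the whole positive cone.
\end{lem}

\begin{proof}
Modulo $\ell$, the form $q$ is nondegenerate, $q(\eta)\neq0$, and $f$ is a nonzero isotropic vector orthogonal to $\eta$. So there is an integral class $e\in\langle\eta,f\rangle^\perp$ such that $\ell$ divides $q(e)$ and $\eta,f,e$ are independent modulo $\ell$. These are congruence conditions. We may thus take the line $\R e$ close to that of a real $(1,1)$-class of $M_0$ orthogonal to $\eta$ and $f$. The Hodge locus of $e$ then meets $B_f$ close to $0$. Let $b$ be very general in the intersection.

The group $\NS(\cM_b)$ contains $\langle\eta,f,e\rangle$ with finite index prime to $\ell$. The square of any of its elements is therefore $q(\eta)$ times a square modulo $\ell$. By \eqref{eq:residue}, it does not lie between $-\nu$ and $-1$.
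\end{proof}

Fix such a point $b$, close enough to $0$, and put $M=\cM_b$ and $\Gamma=\operatorname{Aut}(M)$. By the Torelli theorem \cite[Theorem 1.3]{Mar11}, the image of $\Gamma$ in $O(\NS(M))$ has finite index. So $\Gamma$ fixes no nonzero class of $\NS(M)$, and the translates of the ray of $f$ are dense in the boundary of the positive cone.

By a \emph{fibration} of $M$ we now mean a map $\pi\circ\gamma$ with $\gamma\in\Gamma$. Two fibrations are \emph{distinct} if their classes are not proportional. In that case the sum of their classes is ample, so together they define a finite map to $\PP^N\times\PP^N$.

We will use three properties of $M$.

\smallskip
\noindent\emph{Monodromy.} On $M_0$, a general fibre is a product of $N$ curves of genus one, and the monodromy group contains $SL_2(\Z)^N$. This involves finitely many loops, so it also holds for $\pi:M\to\PP^N$. An abelian subvariety of a very general fibre is invariant under a finite index subgroup of the monodromy group. Hence there are only finitely many such subvarieties.

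\smallskip
\noindent\emph{Chains.} On $M_0$, let one point run through the normalization of a nodal fibre of $S$, while the others stay fixed near $N-1$ distinct smooth fibres. We get a family of standard curves. Each has two distinguished points, lying over the node, where the two branches are not $\sigma$-orthogonal.

These curves deform to standard curves of $M$, contracted by $\pi$, whose class $\rho$ is proportional to $f$. By transversality, each deformed curve still meets a member of the family at each of two distinguished points, in a distinguished point of that member, and the branches are not $\sigma$-orthogonal. Curves that meet lie in the same fibre of $\pi$. So if we keep only the members lying over a small ball of $\PP^N$, every member is the first link of symplectic chains of any length, starting from either distinguished point.

Let $D_0$ be the immersed hypersurface swept out by these members. It contains compact $N$-dimensional components of fibres of $\pi$. It therefore meets every fibre of any fibration distinct from $\pi$.

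\smallskip
\noindent\emph{Translations.} Some $\tau\in\Gamma$ fixes $f$ and acts on $\NS(M)$ as a nontrivial unipotent. By \cite{AV23,AC}, after passing to a power, $\tau$ acts by a translation on each smooth fibre $A_t=\pi^{-1}(t)$. In a local flat trivialization of $H_1(A_t,\R)$, the translation vector is a real analytic map $t\mapsto\beta(t)\in\R^{2N}/\Z^{2N}$. Amerik and Cantat \cite{AC} prove that $\beta$ is generically of rank $2N$. Thus, for $t$ in a subset $P\subset\PP^N$ of full measure, $d\beta_t$ is invertible and $\beta(t)$ generates a dense subgroup. The map $d\beta_t:T_t\PP^N\to\operatorname{Lie}A_t$ is complex linear, because flat sections are holomorphic.

\subsection{General position}

\begin{lem}\label{lem:span}
Let $y\in\pi^{-1}(P)$. Let $\mathcal E$ be a tensor bundle on $M$ associated with an irreducible representation of $Sp_{2N}(\C)$, and let $s$ be a nonzero section of $\mathcal E$ over a Zariski open set $U$. The vectors $(\gamma^*s)(y)$, for $\gamma\in\Gamma$ with $\gamma y\in U$, span $\mathcal E_y$.

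In particular, the tangent spaces at $y$ to the fibres of the fibrations of $M$ that are smooth at $y$ are Zariski dense in the Lagrangian Grassmannian of $T_yM$.
\end{lem}

\begin{proof}
The Zariski closure of $\Gamma y$ contains the fibre of $\pi$ through $y$, hence a fibre of a distinct fibration. So it meets, and therefore contains, every fibre over $P$. Thus $\Gamma y$ is Zariski dense.

The bundle $\mathcal E$ is Hermite--Einstein with irreducible holonomy, so it is stable of degree $0$. The saturated subsheaf generated by the $\gamma^*s$ is $\Gamma$-invariant. Its first Chern class is then zero, so it equals $\mathcal E$. Hence finitely many translates of $s$ are defined and span $\mathcal E$ on a nonempty Zariski open set, which meets $\Gamma y$. This proves the first assertion.

For the second, apply the first to the powers of a Pl\"ucker vector of $\ker d\pi$. This is possible because the graded pieces of the coordinate ring of the Lagrangian Grassmannian are irreducible representations.
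\end{proof}

Given an irreducible algebraic family of standard curves of dimension $2N-2$, let $D$ be the divisor it sweeps out, and let $\Lambda$ be the $2N$-dimensional variety of its members with two distinct marked points. The evaluation $\Lambda\to M\times M$ is an immersion, and it is Lagrangian for $pr_1^*\sigma-pr_2^*\sigma$.

\begin{lem}\label{lem:multisection}
There is such a family with the following properties.
\begin{enumerate}
\item $D$ dominates $\PP^N$, and for very general $t$ each component of $D\cap A_t$ has a dominant Gauss map.
\item The map $\Lambda\to\PP^N\times\PP^N$ is generically \'etale.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the $\sigma$-orthogonals of the tangent spaces to the nonzero abelian subvarieties of very general fibres, including the fibres themselves. There are finitely many at each point, and they vary algebraically. So some nonzero section $s$ of a bundle $\Sym^k\Omega_M$, over a Zariski open set where $\pi$ is smooth, vanishes on all of them.

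Choose $\gamma\in\Gamma$ moving the ray of $f$, and extend the curves of $\gamma D_0$ to an algebraic family. One of its members passes through a point over $P$. By Lemma \ref{lem:span}, after translating the family again, we may assume that $s$ does not vanish on the tangent line at a general point of a general member. This means that, at a very general point, $D$ is tangent neither to the fibre nor to a translate of any nonzero abelian subvariety of it. So $D$ dominates $\PP^N$, and the components of $D\cap A_t$ have finite stabilizers. They are thus ample, and (1) follows.

Suppose that the image $V$ of $\Lambda$ in $\PP^N\times\PP^N$ has positive codimension. As $\Lambda$ is Lagrangian, the tangent space to a general fibre of $\Lambda\to V$ is $\sigma$-dual to the conormal space of $V$. It is therefore constant along this fibre, for the trivialization given by translations. So the components of the fibre are open in translates of nonzero abelian subvarieties of $A_t\times A_{t'}$. Projecting to a factor, we find that $D$ is covered by translates of nonzero abelian subvarieties of fibres, which we have excluded.
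\end{proof}

\subsection{Approximating pairs of fibres}
We say that a standard curve with two marked points is \emph{completable} if it is a component of a symplectic tree whose class is a multiple of $\eta$, and whose nodes avoid the marked points.

\begin{prop}\label{prop:approx}
Fix a fibration of $M$, with fibres $A_t$. For almost all $(t,t')\in\PP^N\times\PP^N$ and all $(y,y')\in A_t\times A_{t'}$, there are a ball $\Omega\subset\C^{2N}$ and a sequence of holomorphic maps $e_k:\Omega\to M\times M$ such that:
\begin{enumerate}
\item $e_k$ converges uniformly to an isomorphism onto a neighbourhood of $(y,y')$ in $A_t\times A_{t'}$;
\item $e_k$ is the evaluation map of an open subset of the space of $2$-pointed standard curves, all of whose members are completable.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\pi$ for the given fibration, and transport $\tau$, $\beta$, $P$, $D$ and $\Lambda$ accordingly. The curves of $\Lambda$ have class in $\Gamma\rho$.

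We first choose finitely many translates $D_i=\gamma_iD_0$, vertical for fibrations distinct from $\pi$. We require that their curve classes $\rho_i$ generate the group spanned by $\Gamma\rho$, and that $\eta$ lie in the interior of the cone they span. The first requirement can be met although one ray is excluded. Indeed, a class $\rho'$ on that ray equals $3\gamma\rho'-3\gamma^2\rho'+\gamma^3\rho'$ for any unipotent $\gamma\in\Gamma$, and we may take $\gamma$ fixing another ray. A multiple of $\eta$ is a combination of the $\rho_i$ with positive integer coefficients. So for every $\rho'\in\Gamma\rho$ there are integers $n_i>0$ with
$$\rho'+\sum n_i\rho_i\in\Z\eta.$$
It follows that a pointed standard curve of class $\rho'$ is completable if it crosses a branch of each $D_i$ transversally, at distinct unmarked points. It suffices to attach at the $i$-th point a chain of length $n_i$.

At a general point $z\in D$, let $\xi(z)\in\operatorname{Lie}A_{\pi(z)}$ be the image under $d\beta\circ d\pi$ of a tangent vector to the curve through $z$. Under the isomorphism $T_t\PP^N\cong(\operatorname{Lie}A_t)^\vee$ given by $\sigma$, the image under $d\pi$ of that vector spans the conormal line of $D\cap A_t$. The complex lines that are not dense in $A_t$ lie in countably many proper complex subspaces. By Lemma \ref{lem:multisection}(1), the line $\C\xi(z)$ is therefore dense in its fibre for almost all $z$.

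Hence almost all $(t,t')$ have the following properties.
\begin{enumerate}
\item[(i)] Both $t$ and $t'$ lie in $P$.
\item[(ii)] There is a point $(R,z,z')\in\Lambda$ over $(t,t')$ at which $\Lambda\to\PP^N\times\PP^N$ is \'etale, and $\C\xi(z)$ is dense in $A_t$.
\item[(iii)] For each $i$, the fibre $A_t$ meets a branch of $D_i$ transversally and is not contained in the Zariski closure of $D_i$.
\end{enumerate}
Property (iii) follows from Sard's theorem, as $D_i$ meets every fibre.

Take local coordinates around $t$ and $t'$. For $(\zeta,\zeta')$ in a bounded subset of $\C^{2N}$ and $k$ large, let $R_k(\zeta,\zeta')$ be the member of $\Lambda$ close to $(R,z,z')$ that lies over $(t+\zeta/k,\,t'+\zeta'/k)$. Let $e_k(\zeta,\zeta')$ be the pair of marked points of $\tau^kR_k(\zeta,\zeta')$. We restrict to a sequence of integers $k$ along which $k\beta(t)$ and $k\beta(t')$ tend to $0$. Since
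$$k\beta(t+\zeta/k)=k\beta(t)+d\beta_t(\zeta)+O(1/k),$$
the maps $e_k$ converge, uniformly on compact sets, to
$$e_\infty(\zeta,\zeta')=\big(z+d\beta_t(\zeta),\ z'+d\beta_{t'}(\zeta')\big).$$
This is a universal covering of $A_t\times A_{t'}$. Taking for $\Omega$ a small ball around a preimage of $(y,y')$, we obtain (1).

Now rescale by a factor $k$ the local parameter of the curves at their first marked point. By the same expansion, the curves $\tau^kR_k(\zeta,\zeta')$ converge, uniformly on compact sets, to the lines
$$s\longmapsto z+d\beta_t(\zeta)+s\,\xi(z),\qquad s\in\C.$$
By (iii), each $D_i$ cuts on $A_t$ a smooth open piece of an algebraic divisor. The vector $\xi(z)$ is not everywhere tangent to this piece, since its line is dense. So the line attached to the centre of $\Omega$ crosses the piece transversally for infinitely many values of $s$. Choose one nonzero value for each $i$, all distinct. After shrinking $\Omega$, these crossings persist on all our curves for $k$ large. This gives (2).
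\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

\begin{prop}\label{prop:key}
Let $\cX\to B$ be as in Theorem \ref{thm:main}, and let $U\subset\cX\times_B\cX$ be a nonempty Euclidean open set. The set
$$E(U)=\{x\in\cX:\ (x,x')\in U\text{ for some }x'\in O_x\}$$
has nonempty interior in $\cX$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:dense}, $U$ meets the fibre over a special point $0$. Take a general pair $(Z,Z_1)$ in this intersection, and form the germ $\cW$ of Section \ref{s:complexes}. We shrink it so that three conditions hold: $(p,p')$ maps $\cW$ into $U$; there is a transverse pair at every point (Lemma \ref{lem:transverse}); and $\pi\circ\iota$ and $\pi\circ\iota'$ are submersions on the fibres over $B_f$. The last condition holds at the initial point, because the points of $Z+Z'$, and likewise those of $Z_1+Z'$, lie on distinct smooth fibres of $S$, and $C$ is transversal to the fibres at $Z'$.

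Choose $b$ and $M=\cM_b$ as in Section \ref{s:fibrations}, with $\cW_b$ nonempty. For almost all $\omega\in\cW_b$, both $\iota(\omega)$ and $\iota'(\omega)$ lie over $P$. Transversality is a Zariski open condition on $(L,L')$. By Lemma \ref{lem:span}, there are two distinct fibrations $\pi_1,\pi_2$ whose fibres form a transverse pair at $\omega$. In other words,
\begin{equation}\label{eq:chart}
(p,\ \pi_1\circ\iota,\ \pi_2\circ\iota'):\cW_b\longrightarrow\cX_b\times\PP^N\times\PP^N
\end{equation}
is a local isomorphism at $\omega$. Take $y\in M$ at which $(\pi_1,\pi_2)$ is \'etale. After moving $\omega$ and $y$ slightly, Proposition \ref{prop:approx} applies to $\pi_1$ at $(\iota(\omega),y)$ and to $\pi_2$ at $(y,\iota'(\omega))$. Let $(e_k^1,e_k^2)$ on $\Omega$ and $(e_k^3,e_k^4)$ on $\Omega'$ be the resulting maps, and put $x=p(\omega)$.

Consider the following equations in $(\omega_1,\zeta,\zeta')\in\cW_b\times\Omega\times\Omega'$:
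\begin{equation}\label{eq:system}
p(\omega_1)=x,\qquad \iota(\omega_1)=e_k^1(\zeta),\qquad e_k^2(\zeta)=e_k^3(\zeta'),\qquad e_k^4(\zeta')=\iota'(\omega_1).
\end{equation}
There are $2n+6N$ equations and as many unknowns. In the limit $k=\infty$ they have a nondegenerate solution with $\omega_1=\omega$, by \eqref{eq:chart} and the choice of $y$. So they have a nondegenerate solution for some finite $k$, which we fix.

This solution involves two completable curves. Complete them to symplectic trees, and let $\cZ$ and $\cZ'$ be the germs of Proposition \ref{prop:tree}. The classes of the trees are multiples of $\eta$, so by Lemma \ref{lem:periods} their Hodge locus is the germ of $B$ at $b$. Let
$$\mathcal S\subset\cW\times_B\cZ\times_B\cZ'$$
be defined by the last three conditions of \eqref{eq:system}, written with the evaluation maps of $\cZ$ and $\cZ'$. These are $6N$ equations. So at our solution
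$$\dim\mathcal S\geq\dim B+(2n+2N)+2N+2N-6N=\dim\cX.$$
By the last assertion of Proposition \ref{prop:tree}, the fibre of $p:\mathcal S\to\cX$ over $x$ is locally the set of solutions of \eqref{eq:system}, which is a single point. Hence $p:\mathcal S\to\cX$ is finite at that point, and its image contains a neighbourhood of $x$.

At every point of $\mathcal S$, the images under $\iota$ and $\iota'$ are joined by two connected curves of genus zero that meet. By Corollary \ref{cor:descent}, $p(\mathcal S)\subset E(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(U_i)$ be a countable basis for the Euclidean topology of $\cX\times_B\cX$. Applying Proposition \ref{prop:key} to the open subsets of $U_i$, we see that the interior of $E(U_i)$ is dense in the open set $pr_1(U_i)$. So $pr_1(U_i)\setminus E(U_i)$ is nowhere dense. Let $\mathcal D$ be the complement of the union of the closures of these sets. By Baire's theorem it is a dense $G_\delta$. For $x\in\mathcal D$ over $b$, every $U_i$ that meets $\{x\}\times\cX_b$ also meets $\{x\}\times O_x$. This proves (1).

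Let $k\subset\C$ be a countable algebraically closed field over which the family is defined. The points of $\cX(\C)$ that are generic over $k$ form the complement of countably many proper subvarieties, so one of them lies in $\mathcal D$. These points are permuted transitively by $\operatorname{Aut}(\C/k)$, which preserves rational equivalence and Zariski density. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:corr}]
The pairs of rationally equivalent points form a countable union of subvarieties of $X\times X$. On each of them $pr_1^*\sigma=pr_2^*\sigma$ by \cite{Mum}, so each has dimension at most $2n$. One that dominates the first factor is therefore generically finite and dominant over both. A very general $x$ avoids the first projections of all the others. We conclude by Theorem \ref{thm:main}(2).
\end{proof}

\section{Further questions}

The correspondences of Corollary \ref{cor:corr} specialize to every fibre of the family, but their limits may have components that dominate neither factor. This is why our argument says nothing about a prescribed fibre or a prescribed point.

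\begin{ques}
Is every orbit on every projective variety of $K3^{[n]}$-type dense?
\end{ques}

Section \ref{s:curves} applies to any deformation type, with $21$ replaced by $b_2-2$. The descent of Section \ref{s:complexes}, on the other hand, needs a larger holomorphic symplectic variety with the same period. Candidates exist for generalized Kummer varieties, whereas we know of none for O'Grady's tenfolds.

\begin{ques}
Does Theorem \ref{thm:main} hold for the other deformation types?
\end{ques}

\end{document}
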